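\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}

\newcommand{\CO}{\mathcal{O}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qpbar}{\overline{\QQ}_p}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Con}{\mathrm{Con}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Roman{introthm}}
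\newtheorem{thm}{Theorem}
\numberwithin{thm}{subsection}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Theta operators in irregular weight]{Theta operators and local-global compatibility in irregular weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A mod $p$ modular form of weight one need not lift to characteristic $0$, and yet its Galois representation is unramified at $p$. This paper proves the corresponding statement for unitary Shimura varieties of arbitrary rank and signature. There are two main results: 1) the Galois representation over a non-Eisenstein Hecke algebra of mod $p$ cusp forms, in the weight of a holomorphic discrete series or limit of discrete series, is Fontaine--Laffaille with the predicted, possibly repeated, weights, and 2) the center of the enveloping algebra gives rise to injective entire theta operators that carry such forms to spaces where they lift. The prime $p$ may be split or inert. It must be large compared with the weight, but not with the level. No ordinarity or genericity is assumed. When the signature varies along a Frobenius orbit, we impose a bound on the multiplicities of the entries of the weight.
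\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The weight of a mod $p$ modular eigenform constrains its Galois representation at $p$. This is one half of the weight part of Serre's conjecture, and the operator $\theta$ of Serre, Swinnerton-Dyer, and Katz is one of the main tools for studying it \cite{Katz, Edi}. In weight at least $2$, eigenforms lift to characteristic $0$, where $p$-adic Hodge theory applies. In weight one they often do not lift. The representation is nevertheless unramified at $p$ \cite{Gross, CV, Edi}, and so is the representation with values in the whole Hecke algebra \cite{Wiese, CG18}.

Eischen and Mantovan \cite{EM} constructed entire theta operators on unitary Shimura varieties at unramified primes, as a step toward Serre's weight conjecture in higher rank. In that setting the role of weight one is played by the holomorphic limits of discrete series. One expects the Galois representation of a mod $p$ form of small weight $\kappa$ to be Fontaine--Laffaille, with weights given by the infinitesimal character $\lambda(\kappa)$. For a limit of discrete series, $\lambda(\kappa)$ has repeated entries. A statement of this kind is also the local input at $p$ required by the modularity lifting method of Calegari and Geraghty \cite{CG18}.

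We prove the following results for a unitary Shimura variety of rank $n$ and any signature, over a CM field $F$ containing an imaginary quadratic field, at a prime $p$ of hyperspecial level. Call $\kappa$ \emph{small} if $p\geq C_0(1+\max|\kappa_{\tau,i}|)$, where $C_0$ is a constant depending only on $n$ and $[F:\QQ]$. The level away from $p$ is arbitrary.

\begin{introthm}[Rough version of Theorem \ref{main}: Local-global compatibility]\label{ThmI}
Let $\kappa$ be the weight of a holomorphic discrete series or limit of discrete series, and assume $\kappa$ is small and balanced. Let $R$ be a non-Eisenstein local factor of the Hecke algebra of mod $p$ cusp forms of weight $\kappa$. Then the associated representation $G_F\to\GL_n(R)$ is Fontaine--Laffaille with weights $\lambda(\kappa)$ at every place above $p$.
\end{introthm}

Being \emph{balanced} (Definition \ref{weightdef}) limits how often an entry of $\kappa$ may be repeated. Every weight is balanced if $F$ is imaginary quadratic, if $p$ splits completely in the maximal totally real subfield of $F$, or if the ordinary locus is nonempty.

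\begin{introthm}[Rough version of Theorem \ref{theta}: New theta operators]\label{ThmII}
Let $\kappa$ be the weight of a holomorphic discrete series or limit of discrete series, and assume $\kappa$ is small. To each element $z$ of the Harish-Chandra center there corresponds an entire, Hecke equivariant differential operator $\Theta_z$ from mod $p$ cusp forms of weight $\kappa$ to a space of forms that lift to characteristic $0$. The operator $\Theta_z$ is injective when $z$ acts as the projector onto a block. It is also injective for certain $z$ that act with square zero, which exist when $\lambda(\kappa)$ has a repeated entry.
\end{introthm}

\begin{rmk}
Theorem \ref{ThmI} concerns the possibly nonreduced algebra $R$, and the local representation itself rather than its semisimplification. It does not cover forms modulo $p^m$ for $m>1$, higher coherent cohomology, or weights of size close to $p$. We also do not prove the converse, which would produce a form of weight $\kappa$ from the local condition.
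\end{rmk}

\subsection{Main ideas and relationship with earlier work}

For Hilbert modular forms, parallel weight one was treated in \cite{DW, ERX}. Diamond and Sasaki \cite{DS} formulated a conjecture in partial weight one. They also introduced the strategy of moving a form to several regular weights and comparing the results on the Galois side. This has been pursued by Wiersema and by Kansal, Levin, and Savitt (see \cite[Section 1.3]{Sonne} for an account, and also \cite{PW}). For $\mathrm{GSp}_4$ there are results for ordinary forms \cite{CG20}. For Picard modular forms at an inert prime, the expected statement is a conjecture in S\"onne's recent paper \cite{Sonne}, which constructs a congruence toward it and announces further work. We know of no earlier result in irregular weight and arbitrary rank.

We follow the strategy of Diamond and Sasaki, with three new ingredients.

The first is a uniform supply of congruences. An exterior power of Verschiebung is a nowhere vanishing horizontal section $h$ of an automorphic bundle, and we set $\Theta_z(f)=z\cdot(f\otimes h)$. On the modular curve this recovers both $\theta$ and multiplication by the Hasse invariant. The use of Verschiebung when the ordinary locus is empty comes from \cite{dSG, EM}. Tensoring and projecting is the translation principle of Jantzen and Zuckerman. The dictionary between differential operators and Verma modules goes back to \cite{FC} and was developed mod $p$ by Ortiz \cite{Ortiz}, who proves injectivity results for generic weights under a vanishing hypothesis. Our weights can lie on walls. Our proof of injectivity extends Katz's calculation at supersingular points \cite{Katz}.

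The second is a way of combining these congruences. Each one gives a crystalline lift with Hodge--Tate weights of size about $p$, and hence a lattice in the mod $p$ $(\varphi,\Gamma)$-module. We build the Fontaine--Laffaille lattice from sums of these lattices. No classification of local Galois representations is needed.

The third handles cases, such as weight one, in which there are too few congruences. The doubling method of \cite{Wiese, CG18} uses the fact that $U_p$ does not lie in the prime-to-$p$ Hecke algebra. We replace $U_p$ by a central element of the enveloping algebra that acts nilpotently. This removes the need for ordinarity and for $q$-expansions.

\subsection{Structure of the paper}

Section \ref{background} fixes notation. Section \ref{flag} proves a vanishing theorem and a nonvanishing theorem on the flag space of the special fiber. Section \ref{operators} uses them to prove Theorem \ref{ThmII}. Section \ref{local} is purely local and gives a criterion for a representation to be Fontaine--Laffaille. In Section \ref{application} we verify this criterion and obtain Theorem \ref{ThmI}.

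\section{Background and setup}\label{background}

\subsection{Shimura varieties}

Let $F$ be a CM field containing an imaginary quadratic field $\mathcal K$, and let $F_0$ be its maximal totally real subfield. Fix a hermitian space of dimension $n\geq2$ over $F$, and consider the PEL moduli space attached to its group of unitary similitudes. We assume $p$ is unramified in $F$, and that the level is neat and at $p$ is the stabilizer of a self-dual lattice.

Let $k$ be a sufficiently large finite field of characteristic $p$, and let $\CO=W(k)$, with Frobenius $\sigma$. Fix $\Qpbar\cong\mathbb C$, and let $\CT$ be the set of embeddings $\CO_F\to\CO$. Write $\tau^*$ for the complex conjugate of $\tau\in\CT$, and $(a_\tau)_{\tau\in\CT}$ for the signature, so that $a_\tau+a_{\tau^*}=n$. Put
\[c_\tau:=a_{\sigma^{-1}\tau},\]
and \textbf{choose a CM type $\Sigma\subset\CT$ such that $c_\tau\leq n/2$ for $\tau\in\Sigma$.} The letter $C$ denotes a positive integer depending only on $n$ and $[F:\QQ]$, not necessarily the same at each occurrence.

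Let $\CX/\CO$ be a smooth projective toroidal compactification of the moduli space. Let $\partial$ be its boundary, a relative normal crossings divisor that may be empty, and let $X=\CX_k$. Let $H=\bigoplus H_\tau$ be the canonical extension of the first de Rham cohomology of the universal abelian scheme. Let $\omega=\bigoplus\omega_\tau\subset H$ be the Hodge bundle, with $\rk\omega_\tau=a_\tau$. We use the following facts. For the first two see \cite[Chapters 6 and 7]{Lan} and \cite[Section 4]{LS}, and for the extension of the third over the boundary see \cite[Section 6]{GK}.
\begin{enumerate}
\item[(X1)] The polarization identifies $H_{\tau^*}$ with $H_\tau^\vee$ and $\omega_{\tau^*}$ with $(H_\tau/\omega_\tau)^\vee$. The Gauss--Manin connection $\nabla$ is integrable with logarithmic poles, and it induces an isomorphism $\bigoplus_{\tau\in\Sigma}\omega_\tau\otimes\omega_{\tau^*}\cong\Omega^1_{\CX}(\log\partial)$.
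\item[(X2)] The line bundle $\det\omega$ is nef and big on each component of $X$. There is an effective divisor $\partial'$ on $\CX$, supported on $\partial$, such that $(\det\omega)^r(-\partial')$ is ample for all large $r$.
\item[(X3)] On $X$, Frobenius and Verschiebung give horizontal exact sequences
\[0\to(H_{\sigma^{-1}\tau}/\omega_{\sigma^{-1}\tau})^{(p)}\to H_\tau\xrightarrow{\ V\ }\omega_{\sigma^{-1}\tau}^{(p)}\to0.\]
Here $(\cdot)^{(p)}$ is pullback by the absolute Frobenius, with its canonical connection.
\end{enumerate}

\subsection{Weights and automorphic forms}\label{weights}

A \emph{weight} is a family $\kappa=(\kappa_\tau)_{\tau\in\CT}$ of sequences of integers $\kappa_{\tau,1}\geq\dots\geq\kappa_{\tau,a_\tau}$. Put $\hgt(\kappa)=1+\max|\kappa_{\tau,i}|$ and
\begin{align*}
\mu_\tau&:=(\kappa_{\tau,a_\tau},\dots,\kappa_{\tau,1},-\kappa_{\tau^*,1},\dots,-\kappa_{\tau^*,a_{\tau^*}}),\\
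\lambda_\tau=\lambda_\tau(\kappa)&:=\mu_\tau+(0,1,\dots,n-1).
\end{align*}
The sequence $\lambda_\tau$ is strictly increasing on each of the intervals of indices $[1,a_\tau]$ and $[a_\tau+1,n]$. As multisets, $\lambda_{\tau^*}=n-1-\lambda_\tau$.

\begin{defi}\label{weightdef}
A weight $\kappa$ is
\begin{enumerate}
\item \emph{holomorphic} if $\kappa_{\tau,a_\tau}+\kappa_{\tau^*,a_{\tau^*}}\geq n-1$, that is $\lambda_{\tau,1}\geq\lambda_{\tau,n}$, whenever $0<a_\tau<n$;
\item \emph{balanced} if, for all $\tau$, no integer occurs in $\kappa_\tau$ more than $\max(c_\tau,n-c_\tau)$ times;
\item \emph{small} if $p\geq C_0\hgt(\kappa)$.
\end{enumerate}
Here $C_0$ depends only on $n$ and $[F:\QQ]$, and is large enough for the finitely many inequalities of this form used below.
\end{defi}

If $\kappa$ is holomorphic, the first $a_\tau$ entries of $\lambda_\tau$ are its largest ones, and the only possible coincidence is $\lambda_{\tau,1}=\lambda_{\tau,n}$. Strict inequalities in (1) correspond to the discrete series, and equality to a limit.

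Let $\fg$ be the Lie algebra of $\prod_{\tau\in\Sigma}\GL_n$ over $\CO$. Let $B$ be the upper triangular Borel subgroup, and $P\supset B$ the parabolic subgroup with blocks of sizes $(a_\tau,n-a_\tau)$. Let $\CP\to\CX$ be the $P$-torsor of frames of $(H_\tau)_{\tau\in\Sigma}$ whose first $a_\tau$ vectors span $\omega_\tau$. The matrix of $\nabla$ in the universal frame is a $\fg$-valued form $\vartheta$. By (X1), it is an isomorphism
\begin{equation}\label{cartan}
\vartheta:T_{\CP}(-\log\partial)\xrightarrow{\sim}\fg\otimes\CO_{\CP}.
\end{equation}

For a representation $W$ of $P$ on a finite free $\CO$-module, let $\CE(W)$ be the vector bundle on $\CX$ whose sections are the $P$-equivariant maps $W\to\CO_\CP$. The standard representation at $\tau$ gives $H_\tau^\vee$. Let $W_\kappa$ be the Weyl module of highest weight $(-\mu_\tau)_{\tau\in\Sigma}$ for the Levi quotient of $P$. Then $\CE(W_\kappa)$ is the automorphic bundle $\omega^\kappa=\bigotimes_{\tau\in\CT}\mathbb S_{\kappa_\tau}(\omega_\tau)$. The spaces of cusp forms over an $\CO$-algebra $\Lambda$ are
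\[S(W,\Lambda):=H^0(\CX_\Lambda,\CE(W)(-\partial)),\qquad S_\kappa(\Lambda):=S(W_\kappa,\Lambda).\]
We also put $A:=\bigotimes_{\tau\in\Sigma}\det\omega_{\sigma^{-1}\tau}$, and write $A=\CE(\nu)$ for a character $\nu$ of $P$.

\subsection{Hecke algebras and Galois representations}

Consider the places $\fl$ of $F$ above the rational primes other than $p$ that split in $\mathcal K$ and at which the level is hyperspecial. Let $\TT$ be the commutative $\CO$-algebra generated by the spherical Hecke algebras of the corresponding factors $\GL_n(F_\fl)$ of the unitary group. It acts on $S(W,\Lambda)$ through prime-to-$p$ quasi-isogenies that preserve the polarization. These respect $H$, $\omega$, $\nabla$, and $V$, so \textbf{all the operators constructed below commute with $\TT$.} Our convention is that the cyclotomic character $\cyc$ has Hodge--Tate weight $-1$.

The following known result combines base change \cite{Shin}, the description of the discrete spectrum of $\GL_n$ \cite{MW}, and \cite{CH}. We normalize the Hecke polynomials $P_\fl\in\TT[x]$ so that it holds as stated.

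\begin{thm}\label{charzero}
Let $\kappa$ be a holomorphic weight such that each $\lambda_\tau(\kappa)$ has distinct entries. Then $\TT$ acts semisimply on $S_\kappa(\Qpbar)$. To each system of eigenvalues is attached a continuous semisimple $\rho:G_F\to\GL_n(\Qpbar)$ for which $\mathrm{Frob}_\fl$ has characteristic polynomial $P_\fl$. It satisfies $\rho^c\cong\rho^\vee\cyc^{1-n}$, and it is crystalline above $p$ with $\HT_\tau(\rho)=\lambda_\tau(\kappa)$.
\end{thm}

A maximal ideal $\fm\subset\TT$ with residue field $k$ is \emph{non-Eisenstein} if the $P_\fl$ mod $\fm$ are the characteristic polynomials of Frobenius in an absolutely irreducible representation $\bar\rho_\fm:G_F\to\GL_n(k)$.

Let $K/\QQ_p$ be finite unramified, and let $R$ be a finite local $k$-algebra with residue field $k$. We say $\rho:G_K\to\GL_n(R)$ is \emph{Fontaine--Laffaille with weights $(\lambda_\tau)$} if two conditions hold. First, as a $G_K$-module it is a subquotient of a lattice in a crystalline representation with Hodge--Tate weights in $[-w,w]$, for some $w$ with $2w\leq p-2$. Second, the Fontaine--Laffaille module \cite{FL} of $\rho\otimes_Rk$ has weights $\lambda_\tau$ at each embedding $\tau$ of $K$.

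\section{The flag space in characteristic $p$}\label{flag}

In this section we show that forms of small weight lift after a twist by $A^p$, and that they cannot vanish on the minimal stratum of the flag space. The flag space and its strata come from \cite{EvdG, GK}. Positivity is used to prove vanishing theorems in a similar way in \cite{LS, Ale}.

\subsection{Positivity}

Let $Y=\CP_k/B$. It is smooth and projective of dimension $d=[F_0:\QQ]\,n(n-1)/2$. On $Y$ each $H_\tau$ has a complete flag $\Fil_\bullet$ passing through $\omega_\tau$. (For $\tau\notin\Sigma$ we take the orthogonal flag.) Let $\CL_{\tau,i}=\Fil_i/\Fil_{i-1}$, with numerical class $x_{\tau,i}$. By Kempf's theorem, the line bundle $\CL_\kappa:=\bigotimes_{\tau\in\Sigma,\,i}\CL_{\tau,i}^{\mu_{\tau,i}}$ has direct image $\omega^\kappa$ on $X$ and no higher direct images.

By (X3), the $i$-th Chern class of $H_\tau$ is $p^i$ times that of $H_{\sigma^{-1}\tau}$. Going around a Frobenius orbit, we find that
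\begin{equation}\label{chern}
\text{the Chern classes of $H_\tau$ of positive degree are numerically zero.}
\end{equation}
In particular, if $\ell$ denotes the class of $\det\omega$, then $A$ has class $\ell/2$.

\begin{lem}\label{nef}
If $p\geq\rk\omega$, then $\omega\otimes\det\omega$ is nef on $X$.
\end{lem}

\begin{proof}
Pull back to a smooth projective curve. After composing with a power of Frobenius, we may assume the Harder--Narasimhan quotients of $\omega$ are strongly semistable \cite{Langer}. Let $s_-\leq s_+$ be the extreme slopes. The bundle $\omega^{(p)}$ is a quotient of $H$, which is an extension of $\omega^\vee$ by $\omega$. Hence $ps_-\geq\min(s_-,-s_+)$. If $s_-<0$, this forces $s_+\geq-ps_-$, and so
\[\deg\omega\geq s_++(\rk\omega-1)s_-\geq-s_-.\]
Thus $s_-+\deg\omega\geq0$ in all cases.
\end{proof}

For $\tau\in\CT$ and $1\leq j\leq a_\tau$, let $\varpi_{\tau,j}$ be the first Chern class of the rank $j$ quotient of $\omega_\tau$ given by the flag. Exterior powers and quotients of nef bundles are nef, so $\varpi_{\tau,j}+n\ell$ is nef. Any combination of all these classes with positive coefficients is nef, and ample relative to $X$. Put
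\[\alpha:=\ell+\sum_{\tau,j}(\varpi_{\tau,j}+n\ell).\]
By (X2), $\alpha^d>0$ on each geometric component of $Y$. Each $x_{\tau,i}$ is, up to sign, one of the $\varpi_{\tau',j}$ or a difference of two of them. Therefore
\begin{equation}\label{alpha}
C\alpha\pm x_{\tau,i}\ \text{ is nef for all $\tau$ and $i$.}
\end{equation}

\subsection{A vanishing theorem}

\begin{prop}\label{vanishing}
For any weight $\kappa$ with $p\geq C\hgt(\kappa)$, we have \[H^1(X,\omega^\kappa\otimes A^p(-\partial))=0.\]
\end{prop}

\begin{proof}
The group is $H^1(Y,K_Y\otimes\mathcal M)$, where $\mathcal M=\CL_\kappa\otimes A^p\otimes K_Y(\partial)^{-1}$. By (X1), the class of $\mathcal M$ is $\sum b_{\tau,j}\varpi_{\tau,j}+p\ell/2$, where $|b_{\tau,j}|\leq C\hgt(\kappa)$, and $b_{\tau,j}=\kappa_{\tau,j}-\kappa_{\tau,j+1}+2$ for $j<a_\tau$. Since $\ell=\sum_\tau\varpi_{\tau,a_\tau}$, for $p\geq C\hgt(\kappa)$ we can rewrite this class as
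\[\sum b'_{\tau,j}(\varpi_{\tau,j}+n\ell)+s\ell\qquad\text{with all $b'_{\tau,j}\geq1$ and $s\geq1$}.\]
The sum of a nef, relatively ample class and the pullback of an ample class is ample. So (X2) shows that $\mathcal M^r(-\partial')$ is ample for all large $r$. Moreover, $Y$, $\partial'$, and $\mathcal M$ lift to $W_2(k)$, and $p\geq d$. Under exactly these hypotheses, \cite[Proposition 11.5]{EV} gives $H^i(Y,\mathcal M^{-1})=0$ for $i<d$. We conclude by Serre duality.
\end{proof}

\subsection{The minimal stratum}

Let $\tau\in\Sigma$. The Frobenius pullback of the flag on $H_{\sigma^{-1}\tau}$ refines the sequence in (X3) to a complete horizontal flag $\Con_\bullet$ on $H_\tau$, with $\Con_{n-c_\tau}=\ker V$. Let $Y_0\subset Y$ be the closed subscheme where $\Fil_\bullet=\Con_\bullet$ for all $\tau\in\Sigma$.

\begin{prop}\label{minimal}
If $\kappa$ is small, a section of $\CL_\kappa$ that vanishes at every geometric point of $Y_0$ is zero.
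\end{prop}

\begin{proof}
We work on a connected component of $Y_{\bar k}$. Near a point of $Y_0$, choose frames adapted to $\Con_\bullet$. The matrix of $\nabla$ in these frames is upper triangular. Frames adapted to $\Fil_\bullet$ are obtained by applying lower unipotent matrices $g$, and $Y_0$ is cut out by the $d$ entries $g_{ij}$ below the diagonals. At our point, the entries below the diagonals of the matrix of $\nabla$ in the new frames are the $dg_{ij}$. By \eqref{cartan}, they form a basis of $\Omega^1_Y(\log\partial)$ there. Exact forms have no residue, so the point is not on the boundary and the $g_{ij}$ are local coordinates. Thus $Y_0$ is finite and reduced.

Next we count its points. The graded pieces of $\Con_\bullet$ have classes $py_{\tau,j}$, where $(y_{\tau,j})_j$ is a permutation of $(x_{\sigma^{-1}\tau,j})_j$. The formula for the class of the diagonal of a flag bundle gives
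\[\#Y_0=\prod_{\tau\in\Sigma}\prod_{i<j}(py_{\tau,j}-x_{\tau,i}).\]
By \eqref{chern}, intersection numbers of the $x_{\tau,i}$ can be computed in a tensor product of coinvariant algebras of symmetric groups. The degree $d$ part of this ring is generated over $\ZZ$ by $\prod_{\tau,j}y_{\tau,j}^{j-1}$. Let $v$ be the absolute value of the degree of this monomial. Then $v>0$, because $\alpha^d>0$, and
\[\#Y_0\geq(p^d-Cp^{d-1})v\geq p^dv/2.\]

The ideal of $Y_0$ is a quotient of $\bigoplus_{\tau,i}\Fil_i\otimes(H_\tau/\Con_i)^\vee$. This bundle is filtered by line bundles with classes $x_{\tau,i}-py_{\tau,j}$. By \eqref{alpha}, it becomes nef after twisting by $Cp\alpha$. So $Cp\alpha-E$ is nef on the blowup of $Y_0$, where $E$ is the exceptional divisor. If a nonzero section of $\CL_\kappa$ vanishes on $Y_0$, then $\CL_\kappa(-E)$ is effective, and
\[0\leq(\CL_\kappa-E)\cdot(Cp\alpha-E)^{d-1}=(Cp)^{d-1}\,\CL_\kappa\cdot\alpha^{d-1}-\#Y_0.\]
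Since $\CL_\kappa\cdot\alpha^{d-1}\leq C\hgt(\kappa)v$, we get $p\leq C\hgt(\kappa)$. This contradicts smallness.
\end{proof}

\section{A new class of entire theta operators}\label{operators}

\textbf{Throughout this section, $\kappa$ is holomorphic and small.} We write $\lambda=\lambda(\kappa)$.

\subsection{The action of the center}

Since $\nabla$ is integrable, the inverse of \eqref{cartan} defines an action of $\fg$ on $\CO_\CP$ by derivations. It is compatible with the action of $P$ and preserves the ideal of the boundary.

Let $Z$ be the ring of polynomials over $\CO$ in variables $X_{\tau,1},\dots,X_{\tau,n}$, $\tau\in\Sigma$, that are symmetric for each $\tau$. The Capelli elements embed $Z$ in the invariants of $\prod\GL_n$ in $U(\fg)$. We normalize the embedding so that $z\in Z$ acts on a highest weight vector of weight $-\mu$ by its value at $(\mu_{\tau,i}+i-1)_{\tau,i}$. Composition with the action on $\CO_\CP$ makes $Z$ act on each $S(W,\Lambda)$ by differential operators, functorially in $W$. On forms of any weight $\kappa'$, it acts by evaluation at $\lambda(\kappa')$.

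\subsection{Construction of the operators}\label{construction}

Let $U=\bigotimes_{\tau\in\Sigma}\bigwedge^{c_\tau}\CO^n$. It has a standard basis $v_I$, indexed by the families $I=(I_\tau)_{\tau\in\Sigma}$ of subsets $I_\tau\subset[1,n]$ of size $c_\tau$. Put
\[W:=W_\kappa\otimes\nu^p\otimes U,\qquad h:=\bigotimes_{\tau\in\Sigma}{\textstyle\bigwedge^{c_\tau}}V\in H^0(X,\CE(\nu^p\otimes U)).\]
By (X3), $h$ is horizontal. This means that the corresponding map $h:U_k\to\CO_{\CP_k}$ commutes with $\fg$.

\begin{defi}
For $z\in Z$, the operator $\Theta_z:S_\kappa(k)\to S(W,k)$ is given by $\Theta_z(f)=z\cdot(f\otimes h)$.
\end{defi}

We now describe the action of $Z$ on the target. Let $\tilde\lambda$ be the family of sequences attached to the weight of $\omega^\kappa\otimes A^p$. Writing $1_J$ for the indicator vector of $J\subset[1,n]$, we have
\begin{equation}\label{tilde}
\tilde\lambda_\tau=\begin{cases}\lambda_\tau+p1_{[1,a_\tau]}&\text{if }\sigma\tau\in\Sigma,\\ \lambda_\tau-p1_{[a_\tau+1,n]}&\text{if }\sigma\tau\notin\Sigma.\end{cases}
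\end{equation}
Call $I_\tau$ \emph{allowed} if $\lambda_\tau-1_{I_\tau}$ is strictly increasing on $[1,a_\tau]$ and on $[a_\tau+1,n]$. Call $I$ allowed if each $I_\tau$ is. By Pieri's rule, $W$ has a $P$-stable filtration with one graded piece $W_{\kappa(I)}\otimes\nu^p$ for each allowed $I$, where $\lambda_\tau(\kappa(I))=\lambda_\tau-1_{I_\tau}$ for $\tau\in\Sigma$.

The corresponding characters $z\mapsto z(\tilde\lambda-1_I)$ of $Z$ are distinct. Hence $S(W,\Qpbar)$ is the direct sum of their eigenspaces, and
\begin{equation}\label{eigen}
\text{the eigenspace indexed by $I$ embeds $\TT$-linearly in }S(W_{\kappa(I)}\otimes\nu^p,\Qpbar).
\end{equation}
These weights satisfy the hypothesis of Theorem \ref{charzero}. In particular, $Z$ acts on $S(W,\CO)$ through its image $\bar Z\subset\prod_I\CO$.

Two allowed families lie in the same \emph{block} if they give the same multisets $\eta_\tau=\lambda_\tau-1_{I_\tau}$ for all $\tau\in\Sigma$. Since $\kappa$ is small, this says that their characters agree mod $p$. So $\bar Z$ contains the characteristic function $e_b$ of each block $b$.

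A block is a product $\prod b_\tau$ of sets with one or two elements. We say $b$ is \emph{doubled at $\tau$} if $b_\tau$ has two elements and the entries of $\eta_\tau$ are distinct. In that case $\lambda_{\tau,1}=\lambda_{\tau,n}$, and $b_\tau=\{I',I''\}$, where $I''$ is obtained from $I'$ by replacing $1$ by $n$. Let $e'_b$ be the characteristic function of $\{I\in b:I_\tau=I'\}$, and put
\[z_b:=pe'_b.\]
This lies in $\bar Z$, because it is a unit multiple of $e_b\prod_i(X_{\tau,i}-\tilde\lambda_{\tau,n}+1)$. It satisfies $z_be_b=z_b$ and $z_b^2=pz_b$.

\begin{thm}\label{theta}
Let $\kappa$ be holomorphic and small.
\begin{enumerate}
\item We have $S(W,k)=S(W,\CO)\otimes k$. In particular, $\Theta_z$ depends only on the image of $z$ in $\bar Z$.
\item For every block $b$, the operator $\Theta_{e_b}$ is injective.
\item If $b$ is doubled at $\tau$, then $(f,f')\mapsto\Theta_{e_b}(f)+\Theta_{z_b}(f')$ is injective on $S_\kappa(k)^2$.
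\end{enumerate}
\end{thm}

\subsection{Proof of Theorem \ref{theta}}

Consider the generalized Verma module
\[\Delta:=U(\fg)\otimes_{U(\Lie P)}(W_\kappa\otimes\nu^p),\]
with highest weight vector $m_0$ and filtration by degree $\Delta^{\leq r}$. By the tensor identity, $\Delta\otimes U\cong U(\fg)\otimes_{U(\Lie P)}W$. So $\Delta\otimes U$ is free over $\CO$, and after inverting $p$ it is a sum of generalized Verma modules, one for each allowed $I$. The ring $\bar Z$ therefore acts faithfully on it.

\begin{lem}\label{singular}
For $r\leq C$, every $B$-eigenvector in $\Delta_k^{\leq r}$ is a multiple of $m_0$.
\end{lem}

\begin{proof}
Write the weight of the eigenvector as $-\mu'+p\nu$, and put $\lambda'_{\tau,i}=\mu'_{\tau,i}+i-1$. The action of $Z$ shows that the multisets $\lambda'_\tau$ and $\lambda_\tau$ agree mod $p$. Their entries are bounded by $C\hgt(\kappa)$, so they are equal. The sum of the first $a_\tau$ entries of $\lambda'_\tau$ exceeds the same sum for $\lambda_\tau$ by the degree of the vector in the factor $\tau$. Since $\kappa$ is holomorphic, this degree is zero. So the vector lies in $(W_\kappa\otimes\nu^p)_k$, which is irreducible because $\kappa$ is small.
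\end{proof}

\begin{prop}\label{injective}
If $z\in Z$ acts nontrivially on $\Delta_k\otimes U$, then $\Theta_z$ is injective.
\end{prop}

\begin{proof}
Let $f\in S_\kappa(k)$ be nonzero. Since $\nu^p$ has zero differential mod $p$, the form $f$ extends to a $\fg$-linear map $f:\Delta_k\to H^0(\CP_k,\CO_{\CP_k})$. The map
\[\Phi:\Delta_k\otimes U\to H^0(\CP_k,\CO_{\CP_k}),\qquad m\otimes v\mapsto f(m)h(v)\]
commutes with $\fg$ and with $P$, and $\Theta_z(f)$ is the restriction of $\Phi\circ z$ to $W_k$.

Suppose $\Theta_z(f)=0$. Then $\ker\Phi$ contains $zW_k$, which is nonzero because $W_k$ generates $\Delta_k\otimes U$. Since $z$ preserves weights, $zW_k\subset\Delta_k^{\leq C}\otimes U$.

Let $\xi=\sum\xi_I\otimes v_I$ be a nonzero element of $zW_k$, and let $I^-=([n-c_\tau+1,n])_\tau$. Among the $I$ with $\xi_I\neq0$, choose one for which the sum of all its elements is maximal. If $I\neq I^-$, there are $\tau$ and $i<n$ with $i\in I_\tau$ and $i+1\notin I_\tau$. Let $J$ be obtained from $I$ by replacing $i$ by $i+1$. Applying the elementary matrix $E_{i+1,i}\in\fg$ to $\xi$ gives an element of $\ker\Phi$ whose coefficient at $v_J$ is $\xi_I\neq0$. Each such step raises the degree by at most one, and after at most $d$ steps we reach $I^-$. Thus, for some $r\leq C$, the space
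\[\{\xi_{I^-}:\xi\in\ker\Phi\cap(\Delta_k^{\leq r}\otimes U)\}\]
is nonzero. It is stable under $B$, since $v_{I^-}$ is the lowest weight vector. By Lemma \ref{singular}, it contains $m_0$. So there is $\xi\in\ker\Phi$ with $\xi_{I^-}=m_0$.

The function $f(m_0)$ is the section of $\CL_\kappa$ corresponding to $f$. By Proposition \ref{minimal}, it is nonzero at a frame lying over a point of $Y_0$. At that frame, $\ker V$ is spanned by the first $n-c_\tau$ basis vectors. So $h(v_I)$ vanishes there for $I\neq I^-$, and $h(v_{I^-})$ does not. Hence $\Phi(\xi)\neq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theta}]
Part (1) follows from Proposition \ref{vanishing}, applied to the weights $\kappa(I)$. A nonzero idempotent endomorphism of a free $\CO$-module is nonzero mod $p$, so (2) follows from Proposition \ref{injective}.

For (3), we first show that $z_b$ acts nontrivially on $\Delta_k\otimes U$. The module and the element are both tensor products over $\Sigma$, and the factors of $z_b$ away from $\tau$ are nonzero idempotents. So we may consider the factor $\tau$ alone. We use a partial trace, as in \cite{Bernstein}. For $z\in Z$, the trace over $U$ of the action of $z$ on $\Delta\otimes U$ is the action on $\Delta$ of a central element. It is the scalar
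\[\sum_I z(\tilde\lambda-1_I)\frac{\mathrm{Van}(\tilde\lambda-1_I)}{\mathrm{Van}(\tilde\lambda)},\qquad\text{where }\mathrm{Van}(x)=\prod_{i<j}(x_j-x_i).\]
Indeed, for finite-dimensional modules in characteristic $0$ this formula follows from Pieri's rule and Weyl's dimension formula. It extends to all highest weights with $\mathrm{Van}\neq0$ by Zariski density.

The terms with $I$ not allowed vanish. For $z$ lifting $z_b$, the sum is therefore
\[p\,\mathrm{Van}(\tilde\lambda-1_{I'})/\mathrm{Van}(\tilde\lambda).\]
Here $\mathrm{Van}(\tilde\lambda-1_{I'})$ is a unit, because $\eta_\tau$ has distinct entries. The denominator has valuation one, because $\tilde\lambda_1-\tilde\lambda_n=p$ and all other differences are units. So the partial trace is a unit, and $z_b$ acts nontrivially mod $p$. By Proposition \ref{injective}, $\Theta_{z_b}$ is injective.

Finally, suppose $\Theta_{e_b}(f)+\Theta_{z_b}(f')=0$. Applying $z_b$ gives $\Theta_{z_b}(f)=0$. So $f=0$, and then $f'=0$.
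\end{proof}

\subsection{Existence of enough blocks}

The next lemma is the only place where we use the condition of being balanced.

\begin{lem}\label{enough}
Assume $\kappa$ is also balanced. Let $\tau\in\Sigma$ and $t\in\ZZ$. Then either there is an allowed $I_\tau$ containing no index $i$ with $\lambda_{\tau,i}=t$, or $t=\lambda_{\tau,1}=\lambda_{\tau,n}$ and there is a block that is doubled at $\tau$.
\end{lem}

\begin{proof}
A \emph{run} is a maximal subinterval of $[1,a_\tau]$ or of $[a_\tau+1,n]$ on which $\mu_\tau$ is constant. A set of size $c_\tau$ is allowed exactly when it meets every run in an initial segment. Since $\kappa$ is balanced and $c_\tau\leq n/2$, runs have length at most $n-c_\tau$.

Remove from $[1,n]$ each index $i$ with $\lambda_{\tau,i}=t$, together with the later indices in its run. If at most $n-c_\tau$ indices are removed, the rest contains an allowed set, and we are done. This always happens if $t$ occurs at most once.

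Otherwise $t=\lambda_{\tau,1}=\lambda_{\tau,n}$, and the removed set is $[1,m]\cup\{n\}$, where $[1,m]$ is the first run. The only remaining case is $m=n-c_\tau$. Then $I'=\{1\}\cup[m+1,n-1]$ and $I''=[m+1,n]$ are allowed and give the same multiset. Its entries are distinct, because the first $a_\tau$ entries of $\lambda_\tau-1_{I''}$ are at least $t$ and the others are less than $t$.
\end{proof}

\section{Lattices in $(\varphi,\Gamma)$-modules}\label{local}

In this section $p$ is odd, $K/\QQ_p$ is finite unramified, and $\tau$ runs over the embeddings $\CO_K\to\CO$. We prove a criterion for a representation to be Fontaine--Laffaille in terms of crystalline lifts whose weights lie outside the Fontaine--Laffaille range.

\subsection{Statement of the criterion}

Fix integers $0\leq a_\tau\leq n$, and put $c_\tau=a_{\sigma^{-1}\tau}$. Fix multisets $\lambda_\tau$ of $n$ integers in $[-w,w]$, where $2w+2<p-1$. Let $R$ be a finite local $k$-algebra with residue field $k$, and let $\rho:G_K\to\GL_n(R)$ be continuous.

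\begin{defi}\label{congruence}
A \emph{congruence} for $(\rho,\lambda,a)$ consists of a reduced, finite flat, local $\CO$-algebra $T$, a surjection $T\to R$, a lift $\rho_T:G_K\to\GL_n(T)$ of $\rho$, and multisets $\eta_\tau$ obtained from $\lambda_\tau$ by subtracting $1$ from $c_\tau$ entries. We require that at every point $T\to\Qpbar$ the representation is crystalline, with $\HT_\tau$ obtained from $\eta_\tau$ by adding $p$ to $a_\tau$ entries.

For $t\in\ZZ$, the congruence \emph{detects} $(\tau,t)$ if one of the following holds.
\begin{enumerate}
\item[(a)] No entry of $\lambda_\tau$ equal to $t$ is changed in forming $\eta_\tau$.
\item[(b)] Exactly one such entry is changed, and the entries of $\eta_\tau$ are distinct. There are an idempotent $e\in T[1/p]$ and a multiset $\xi$ such that
\[\HT_\tau=\begin{cases}\{t-1+p,\ t\}\cup\xi&\text{at the points where }e=1,\\ \{t-1,\ t+p\}\cup\xi&\text{at the points where }e=0.\end{cases}\]
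Moreover, $T\to R$ extends to a ring homomorphism $T[pe]\to R[\varepsilon]/(\varepsilon^2)$ that sends $pe$ to $\varepsilon$.
\end{enumerate}
We say $\tau$ is \emph{controlled} for $(\rho,\lambda,a)$ if, for every $t$, some congruence detects $(\tau,t)$.
\end{defi}

\begin{thm}\label{criterion}
Suppose each $\tau$ is controlled either for $(\rho,\lambda,a)$ or for $(\rho^\vee,-\lambda,n-a)$. Then $\rho$ is Fontaine--Laffaille with weights $(\lambda_\tau)$.
\end{thm}

\subsection{Wach modules}

Let $\pi$ be the usual variable of the cyclotomic theory of $(\varphi,\Gamma)$-modules. Put $q=\sum_{x\in\mathbb F_p}(1+\pi)^{[x]}$ and $u=q-p$. Then $\ZZ_p[[u]]$ is the ring of invariants of the torsion subgroup of $\Gamma$ in $\ZZ_p[[\pi]]$, and we pass to such invariants throughout. Let $\gamma\in\Gamma$ satisfy $\cyc(\gamma)=1+p$. We have
\[\gamma(q)\equiv q\pmod{uq},\qquad\gamma(q)\equiv(1+p)q\pmod{q^2}.\]
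Modulo $p$, it follows that $\gamma(u)\equiv u-u^2\pmod{u^3}$. Also $\varphi(u)=u^p$ modulo $p$.

Fontaine's exact tensor functor attaches to a finite-dimensional $k$-representation $M$ of $G_K$ a module $D(M)=\bigoplus D(M)_\tau$. Each $D(M)_\tau$ is a $k((u))$-vector space of dimension $\dim M$ with a semilinear action of $\gamma$, and $\varphi$ identifies $\varphi^*D(M)_{\sigma\tau}$ with $D(M)_\tau$.

Let $\Lambda$ be a stable $\CO$-lattice in a crystalline representation. Its Wach module $\bN(\Lambda)=\bigoplus\bN_\tau$ is a sum of free $\CO[[u]]$-modules of rank $\rk\Lambda$. It is functorial, and $\bN(\Lambda)[1/p]$ depends only on $\Lambda[1/p]$. It has the following properties \cite[Sections II and III]{Berger}. (We label the components so that they match the labels of the Hodge--Tate weights. A uniform shift of labels by $\sigma$ affects nothing else.)
\begin{enumerate}
\item[(W1)] The action of $\gamma$ on $\bN/u\bN$ is trivial, and $(\bN/p\bN)[1/u]=D(\Lambda/p\Lambda)$.
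\item[(W2)] If the Hodge--Tate weights lie in $[h_-,h_+]$, then $q^{h_+}\bN_\tau\subset\varphi^*\bN_{\sigma\tau}\subset q^{h_-}\bN_\tau$. Moreover, $\det\varphi^*\bN_{\sigma\tau}=q^s\det\bN_\tau$, where $s$ is the sum of $\HT_\tau$.
\item[(W3)] On $(\bN_\tau/q\bN_\tau)[1/p]$, the operator $\gamma$ is semisimple with eigenvalues $(1+p)^{-h}$, for $h\in\HT_\tau$.
\end{enumerate}
Put $\delta:=(\gamma-1)/u$. This operator preserves $\bN$ and $q\bN$. Its eigenvalues on $\bN_\tau/q\bN_\tau$ are the numbers
\[\langle h\rangle:=\bigl(1-(1+p)^{-h}\bigr)/p,\qquad h\in\HT_\tau.\]
Note that $\langle h\rangle\equiv h\pmod p$, and that $\langle h+p\rangle-\langle h\rangle$ has valuation exactly one. A finite $\CO$-module with an action of $\delta$ decomposes according to the eigenvalues of $\delta$ mod $p$. We call the summand for the residue class of $s$ its \emph{$s$-part}.

\subsection{Lattices modulo $p$}

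A \emph{lattice} in $D(M)$ is a family $N$ of $k[[u]]$-lattices $N_\tau\subset D(M)_\tau$ that are stable under $\delta$. Its \emph{eigenvalues} at $\tau$ are those of $\delta$ on $N_\tau/uN_\tau$. Its \emph{weights} at $\tau$ are the integers $h_i$ such that $\varphi^*N_{\sigma\tau}$ has basis $(u^{h_i}x_i)$ for some basis $(x_i)$ of $N_\tau$.

Replacing $N_\tau$ by $uN_\tau$ subtracts $1$ from the weights and eigenvalues at $\tau$, and adds $p$ to the weights at $\sigma^{-1}\tau$. A lattice induces a lattice on every subquotient of $M$. Upper and lower bounds on the weights pass to these lattices. The multiset of eigenvalues and the sum of the weights are additive in exact sequences.

We use the following theorem of Wach \cite[Section 3]{Wach}, stated here after a Tate twist.
\begin{enumerate}
\item[(W4)] If $D(M)$ has a lattice with all weights in $[-w,w]$, where $2w\leq p-2$, then $M$ is a subquotient of a lattice in a crystalline representation with Hodge--Tate weights in $[-w,w]$.
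\end{enumerate}

The next lemma is an elementary counterpart of a result for Breuil--Kisin modules due to Gee and Kisin and to Gao and Liu (see \cite{BGK}).

\begin{lem}\label{sen}
The multiset of eigenvalues of a lattice at $\tau$ is the reduction mod $p$ of its multiset of weights at $\tau$.
\end{lem}

\begin{proof}
The module $N'=\varphi^*N_{\sigma\tau}$ has a basis fixed by $\gamma$ modulo $u^pN'$. So $\delta$ acts on $u^{-j}N'/u^{1-j}N'$ by the scalar $j$. Let $F_j$ be the image of $N_\tau\cap u^{-j}N'$ in $N_\tau/uN_\tau$. Then $(\delta-j)F_j\subset F_{j-1}$, and $\dim F_j$ is the number of weights that are at most $j$.
\end{proof}

Call a lattice \emph{bounded below} if all its weights are at least $-w-1$, and \emph{bounded above} if they are all at most $w+1$. Call it \emph{narrow} if it is both. A finite sum of lattices bounded below is bounded below, and duality exchanges the first two notions.

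\begin{lem}\label{compare}
If $N$ is bounded below and $N'$ is bounded above, then $N\subset N'$. In particular, a narrow lattice is unique.
\end{lem}

\begin{proof}
Let $r$ be the least integer with $u^rN\subset N'$. Then $pr$ is the least integer with $u^{pr}\varphi^*N\subset\varphi^*N'$. The bounds give
\[u^{r+2w+2}\varphi^*N\subset u^{r+w+1}N\subset u^{w+1}N'\subset\varphi^*N'.\]
So $(p-1)r\leq2w+2<p-1$, and $r\leq0$.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}

We may enlarge $k$. We may also replace $K$ by a finite unramified extension $K'$. Indeed, the hypotheses persist, $\rho$ embeds in the induction of $\rho|_{G_{K'}}$, and unramified induction preserves crystalline representations and the range of their weights. We therefore assume that the composition factors $\chi_1,\dots,\chi_n$ of $\bar\rho=\rho\otimes_Rk$ are characters. We refer to the rank one lattices induced by a lattice on a composition series as its \emph{pieces}.

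\subsubsection*{Step 1: The pieces arising from a congruence}

Fix a congruence. Let $\Lambda$ be a stable lattice in $\rho_T[1/p]^{\oplus s}$, and put $r=s\rk_\CO T$. Choose any composition series of $\Lambda/p\Lambda$. Its factors are the $\chi_i$, each repeated $r$ times.

By (W2), (W3), and Lemma \ref{sen}, the weight at $\tau$ of a piece of $\bN(\Lambda)/p$ has the form $\epsilon_\tau+p\beta_\tau$, with $\epsilon_\tau\in[-w-1,w]$ and $\beta_\tau\in\{0,1\}$. As the piece varies, the $\epsilon_\tau$ form $r$ copies of $\eta_\tau$. The determinant formula in (W2) then shows that $\beta_\tau=1$ for exactly $ra_\tau$ pieces.

Multiply the component at each $\tau$ of a piece by $u^{-\beta_{\sigma^{-1}\tau}}$. The result has weights $\epsilon_\tau+\beta_{\sigma^{-1}\tau}$, so it is narrow. Thus each $\chi_i$ has a narrow lattice $N(\chi_i)$. (By duality, a congruence for $\rho^\vee$ gives the same conclusion.) Call the weight of $N(\chi_i)$ at $\tau$ the \emph{type} at $\tau$ of $\chi_i$ and of its pieces. Let $\lambda'_\tau$ be the multiset of types of $\chi_1,\dots,\chi_n$.

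At $\tau$, a piece of type $t$ is of one of two kinds. Either it equals $N(\chi_i)_\tau$ and has eigenvalue $t$, or it equals $uN(\chi_i)_\tau$ and has eigenvalue $t-1$. We call it \emph{full} in the first case and \emph{lowered} in the second. Exactly $rc_\tau$ pieces are lowered at $\tau$. Hence
\begin{equation}\label{sum}
\text{$\lambda'_\tau$ and $\lambda_\tau$ have the same sum.}
\end{equation}
Write $n_t(\cdot)$ for the number of entries of a multiset that are at least $t$. Counting eigenvalues gives
\begin{equation}\label{count}
\#\{\text{pieces of type $t$ lowered at $\tau$}\}=r\bigl(n_t(\lambda'_\tau)-n_t(\eta_\tau)\bigr).
\end{equation}

\subsubsection*{Step 2: If $\tau$ is controlled for $(\rho,\lambda,a)$, then $\lambda'_\tau=\lambda_\tau$}

By \eqref{sum}, it suffices to prove $n_t(\lambda'_\tau)\geq n_t(\lambda_\tau)$ for every $t$. Take a congruence detecting $(\tau,t)$, and let $\bN=\bN(\rho_T)$ and $r=\rk T$. In case (a) we have $n_t(\eta_\tau)=n_t(\lambda_\tau)$, so the inequality follows from \eqref{count}. In case (b) we have $n_t(\eta_\tau)=n_t(\lambda_\tau)-1$, so we must show that some piece of type $t$ is lowered. Suppose none is. We will deduce that $pe\in T$.

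Filter $T/pT$ by ideals with successive quotients $k$. This filters $\rho_T/p$ by copies of $\bar\rho$, and we refine each copy by one fixed composition series. Since $\eta_\tau$ has distinct entries, each eigenvalue occurs on exactly $r$ pieces. By \eqref{count}, the number of these that are lowered is a multiple of $r$. So the pieces with a given eigenvalue are all lowered or all full. By assumption, those with eigenvalue $t-1$ are full.

Let $\bN^\flat\subset\bN_\tau$ be the preimage of the sum of the parts of $\bN_\tau/q\bN_\tau$ belonging to lowered eigenvalues. It is a $T[[u]]$-module stable under $\delta$ and $\gamma$. Since $\bN_\tau/\bN^\flat$ is free over $\CO$, the module $\bN^\flat/p$ embeds in $\bN_\tau/p$. By construction, each of its pieces equals $uN(\chi_i)_\tau$.

Now $\bN^\flat/p$ induces a $k[[u]]$-lattice in each copy of $D(\bar\rho)_\tau$. Multiplication by a suitable element of $T$ maps the lattice in the top copy into the lattice in any other copy. The two have the same pieces, so this map is bijective. By Nakayama's lemma, $\bN^\flat$ is generated by $n$ elements over $T[[u]]$. Comparing ranks, it is free.

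Consequently the $(t-2)$-part of $\bN^\flat/q\bN^\flat$ is free over $T$, and the trace of $\delta$ on it lies in $T$. We compute this trace at each point of $T$ from the exact sequence
\[0\to q\bN_\tau/q\bN^\flat\to\bN^\flat/q\bN^\flat\to\bN^\flat/q\bN_\tau\to0.\]
A Hodge--Tate weight $h$ contributes the eigenvalue $\langle h\rangle$ if its residue class is lowered, and $\langle h-1\rangle$ if it is full. The weight congruent to $t-1$ therefore contributes $\langle t-2+p\rangle$ where $e=1$, and $\langle t-2\rangle$ where $e=0$. The weight congruent to $t$ does not contribute to this part. The contribution of $\xi$ is the same at all points. So the trace is a constant plus a unit multiple of $pe$, and $pe\in T$. This is impossible, since $T$ maps into $R$ and $pe$ maps to $\varepsilon$.

\subsubsection*{Step 3: Lattices that are full at $\tau$}

Let $\tau$ be controlled for $(\rho,\lambda,a)$. Let $Q$ be a finite $R$-module, and fix a composition series of $M=\rho\otimes_RQ$. We claim that $D(M)$ has a lattice that is bounded below and whose pieces are all full at $\tau$.

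By Lemma \ref{compare}, the pieces of any lattice bounded below are contained in the narrow ones. We may take sums of lattices. So it suffices to find, for each $t$, a lattice bounded below whose pieces of type $t$ are full at $\tau$.

Take a congruence detecting $(\tau,t)$, and a surjection $R^s\to Q$. These give a surjection $\pi_0:\rho_T^{\oplus s}\to M$. Put $\bN=\bN(\rho_T^{\oplus s})$, and let $L=\pi_0(\bN)\subset D(M)$. It is bounded below, and its pieces are among those considered in Step 1. In case (a), Step 2 and \eqref{count} show that no piece of type $t$ is lowered, so $L$ works.

In case (b), put $z=pe$ and $\bN'=\bN(\rho_T^{\oplus s}\otimes_TT[z])\supset\bN$. Taking the coefficient of $\varepsilon$ defines a $T$-linear surjection $T[z]\to R$, and hence a surjection $\pi_1:\rho_T^{\oplus s}\otimes_TT[z]\to M$. For $x\in\bN$, we have
\[\pi_1(x)=0,\qquad\pi_1(zx)=\pi_0(x).\]
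So $L':=\pi_1(\bN')$ contains $L$. It is bounded below, and Step 1 applies to its pieces as well.

By (W3), $\delta$ acts on the $(t-1)$-part of $\bN'_\tau/q\bN'_\tau$ as $\langle t-1\rangle+cz$, for a unit $c\in\ZZ_p^\times$. Let $x\in\bN_\tau$ reduce into the $(t-1)$-part of $\bN_\tau/q\bN_\tau$. Then
\[czx\in\delta x-\langle t-1\rangle x+q\bN'_\tau\subset\bN_\tau+q\bN'_\tau.\]
Applying $\pi_1$ gives $\pi_0(x)\in uL'_\tau$. In other words, the map $L_\tau/uL_\tau\to L'_\tau/uL'_\tau$ vanishes on the $(t-1)$-part.

Suppose a piece of $L'$ of type $t$ were lowered at $\tau$. The corresponding piece of $L$ is contained in it, and is full or lowered, so the two would be equal at $\tau$. The map above would then be bijective on a graded piece with eigenvalue $t-1$, a contradiction. So $L'$ works.

\subsubsection*{Step 4: Conclusion}

Applying Step 2 to $\rho$ or to $\rho^\vee$, we get $\lambda'_\tau=\lambda_\tau$ for every $\tau$. Fix a composition series of $\rho$ as a $k$-representation, and let $J$ be the set of embeddings controlled for $(\rho,\lambda,a)$.

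Summing the lattices from Step 3 with $Q=R$ gives a lattice $N^-$ in $D(\rho)$ that is bounded below and has full pieces at every $\tau\in J$. The $k$-linear dual of $\rho$ is $\rho^\vee\otimes_R\Hom_k(R,k)$. Applying Step 3 to it and dualizing gives a lattice $N^+$ in $D(\rho)$ that is bounded above and has full pieces at every $\tau\notin J$. (If $J$ or its complement is empty, only one of these lattices is needed.) By Lemma \ref{compare}, $N^-\subset N^+$. Define
\[N_\tau=N^-_\tau\ \text{ for }\tau\in J,\qquad N_\tau=N^+_\tau\ \text{ for }\tau\notin J.\]
All the pieces of $N$ are narrow. If $\sigma\tau\in J$, then
\[\varphi^*N_{\sigma\tau}\subset u^{-w-1}N^-_\tau\subset u^{-w-1}N_\tau.\]
If $\sigma\tau\notin J$, then
\[\varphi^*N_{\sigma\tau}\supset u^{w+1}N^+_\tau\supset u^{w+1}N_\tau.\]
So at each $\tau$, the weights of $N$ are either all at least $-w-1$ or all at most $w+1$.

By Lemma \ref{sen}, the weights of $N$ at $\tau$ can be matched with the types of its pieces so that matched integers are congruent mod $p$. The types lie in $[-w,w]$. By the one-sided bound, either every weight is at least its matching type, or every weight is at most its matching type. The two multisets have the same sum, so they are equal.

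Thus all weights of $N$ lie in $[-w,w]$, and (W4) applies. Finally, each $\chi_i$ is the reduction of a crystalline character whose Hodge--Tate weights are its types. So the Fontaine--Laffaille weights of $\bar\rho$ are $\lambda'_\tau=\lambda_\tau$. \qed

\section{Application to mod $p$ Galois representations}\label{application}

We now use the operators of Section \ref{operators} to produce the congruences required in Section \ref{local}.

\subsection{Local-global compatibility}

\begin{thm}\label{main}
Let $\kappa$ be holomorphic, balanced, and small. Let $\fm\subset\TT$ be a non-Eisenstein maximal ideal with $S_\kappa(k)_\fm\neq0$, and let $R$ be the image of $\TT$ in the endomorphism ring of $S_\kappa(k)_\fm$. There is a continuous representation $\rho:G_F\to\GL_n(R)$, unique up to conjugation, for which $\mathrm{Frob}_\fl$ has characteristic polynomial $P_\fl$. For every place $\fp\mid p$ of $F$, the restriction $\rho|_{G_{F_\fp}}$ is Fontaine--Laffaille with weights $(\lambda_\tau(\kappa))_{\tau\mid\fp}$.
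\end{thm}

\begin{proof}
For each block $b$, let $T_b$ be the image of $\TT$ in the endomorphism ring of $e_bS(W,\CO)_\fm$. By Theorem \ref{theta}(1) and (2), $S_\kappa(k)_\fm$ embeds in the reduction of this module. So $T_b$ is a finite flat local $\CO$-algebra that surjects onto $R$. By \eqref{eigen} and Theorem \ref{charzero}, it is reduced, and there is a Galois representation at each of its $\Qpbar$-points.

The places $\fl$ have density one, and $\bar\rho_\fm$ is absolutely irreducible. By \cite{Carayol}, these representations come from a representation $\rho_b:G_F\to\GL_n(T_b)$, and a lift of $\bar\rho_\fm$ is determined by its traces. The pushforward $\rho$ of $\rho_b$ to $R$ is therefore independent of $b$, and it satisfies $\rho^c\cong\rho^\vee\cyc^{1-n}$.

Fix $\fp$, and put $w=\hgt(\kappa)+n$. Let $\psi:G_{F_\fp}\to\CO^\times$ be a crystalline character with
\[\HT_\tau(\psi)=p\cdot1_{\sigma\tau\notin\Sigma}-1_{\tau\notin\Sigma}.\]
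The fundamental character attached to $\sigma\tau$ is the $p$-th power of the one attached to $\tau$. So $\psi$ is unramified mod $p$, and we may choose it to be trivial mod $p$.

We claim that $\rho_b|_{G_{F_\fp}}\otimes\psi$ is a congruence in the sense of Definition \ref{congruence}. Consider a point of $T_b$ in the eigenspace indexed by $I\in b$. For $\tau\notin\Sigma$, define $I_\tau=\{n+1-i:i\notin I_{\tau^*}\}$, a set of size $c_\tau$. By \eqref{tilde} and Theorem \ref{charzero}, the Hodge--Tate weights at this point are
\begin{equation}\label{HTfinal}
\lambda_\tau-1_{I_\tau}+p1_{[1,a_\tau]}\qquad\text{for all }\tau\mid\fp.
\end{equation}
The multisets $\lambda_\tau-1_{I_\tau}$ depend only on $b$, which proves the claim.

Let $\tau\in\Sigma$ lie above $\fp$, and let $t\in\ZZ$. In the first case of Lemma \ref{enough}, complete $I_\tau$ to an allowed family. Its block detects $(\tau,t)$ through condition (a). In the second case, let $b$ be doubled at $\tau$. The Hecke eigenvalues determine the weights \eqref{HTfinal}, and hence $I$. So $e'_b$ acts through an idempotent $e\in T_b[1/p]$, and the weights have the form required in condition (b). By Theorem \ref{theta}(3), the map
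\[f+\varepsilon f'\mapsto\Theta_{e_b}(f)+\Theta_{z_b}(f')\]
embeds $S_\kappa(k)_\fm\otimes k[\varepsilon]/(\varepsilon^2)$ in $e_bS(W,k)_\fm$. It is $\TT$-linear, and it intertwines $\varepsilon$ with $z_b=pe$. This gives the homomorphism $T_b[pe]\to R[\varepsilon]/(\varepsilon^2)$ required in (b). Thus every $\tau\in\Sigma$ is controlled for $(\rho,\lambda,a)$.

If $\tau\notin\Sigma$, then $\tau^*\in\Sigma$ is controlled at the place conjugate to $\fp$. Transport those congruences by complex conjugation and twist them by $\cyc^{n-1}$. Since $\rho^c\cong\rho^\vee\cyc^{1-n}$, $\lambda_{\tau^*}=n-1-\lambda_\tau$, and $a_{\tau^*}=n-a_\tau$, we find that $\tau$ is controlled for $(\rho^\vee,-\lambda,n-a)$. Theorem \ref{criterion} now applies.
\end{proof}

\subsection{Consequences for the weight part of Serre's conjecture}

\begin{cor}\label{serre}
Under the hypotheses of Theorem \ref{main}, the following hold.
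\begin{enumerate}
\item For every $\fp\mid p$, the representation $\bar\rho_\fm|_{G_{F_\fp}}$ has a crystalline lift with Hodge--Tate weights $(\lambda_\tau(\kappa))_{\tau\mid\fp}$.
\item Among the holomorphic, balanced, small weights, $\kappa$ is the only one in which $\bar\rho_\fm$ arises from a mod $p$ cusp form of the given signature, at any level prime to $p$.
\end{enumerate}
\end{cor}

\begin{proof}
A Fontaine--Laffaille module over $k$ lifts to one over $\CO$ with the same weights, which gives (1). For (2), the Fontaine--Laffaille weights depend only on $\bar\rho_\fm$, and a holomorphic weight is determined by the multisets $\lambda_\tau$.
\end{proof}

\begin{rmk}
Let $F$ be imaginary quadratic, and take the signature $(2,1)$. The weight $\kappa_\tau=(m+1,1)$, $\kappa_{\tau^*}=(1)$ is the irregular Picard weight denoted $(m,2)$ in \cite{Sonne}, up to a twist. Here $\lambda_\tau=\{m+2,1,1\}$. For non-Eisenstein cusp forms and $p\geq C_0(m+2)$, Corollary \ref{serre} gives a crystalline lift with the weights predicted by the conjecture in \cite{Sonne}. That conjecture asks in addition that the lift be conjugate self-dual, and it allows all $m\leq p-1$.
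\end{rmk}

\begin{thebibliography}{EvdG09}

\bibitem[Ale25]{Ale} T.~Alexandre, \emph{Vanishing results for the coherent cohomology of automorphic vector bundles over the Siegel variety in positive characteristic}, Algebra Number Theory \textbf{19} (2025).

\bibitem[Ber04]{Berger} L.~Berger, \emph{Limites de repr\'esentations cristallines}, Compos. Math. \textbf{140} (2004).

\bibitem[Ber90]{Bernstein} J.~Bernstein, \emph{Trace in categories}, Progr. Math. \textbf{92}, Birkh\"auser, 1990.

\bibitem[BGK26]{BGK} B.~Bhatt, T.~Gee, and M.~Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance}, arXiv:2607.08660.

\bibitem[Car94]{Carayol} H.~Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. \textbf{165} (1994).

\bibitem[CG18]{CG18} F.~Calegari and D.~Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. \textbf{211} (2018).

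\bibitem[CG20]{CG20} F.~Calegari and D.~Geraghty, \emph{Minimal modularity lifting for nonregular symplectic representations}, Duke Math. J. \textbf{169} (2020).

\bibitem[CH13]{CH} G.~Chenevier and M.~Harris, \emph{Construction of automorphic Galois representations, II}, Camb. J. Math. \textbf{1} (2013).

\bibitem[CV92]{CV} R.~Coleman and J.~F.~Voloch, \emph{Companion forms and Kodaira--Spencer theory}, Invent. Math. \textbf{110} (1992).

\bibitem[dSG19]{dSG} E.~de Shalit and E.~Goren, \emph{Theta operators on unitary Shimura varieties}, Algebra Number Theory \textbf{13} (2019).

\bibitem[DS17]{DS} F.~Diamond and S.~Sasaki, \emph{A Serre weight conjecture for geometric Hilbert modular forms in characteristic $p$}, arXiv:1712.03775.

\bibitem[DW15]{DW} M.~Dimitrov and G.~Wiese, \emph{Unramifiedness of Galois representations attached to weight one Hilbert modular eigenforms mod $p$}, arXiv:1508.07722.

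\bibitem[Edi92]{Edi} B.~Edixhoven, \emph{The weight in Serre's conjectures on modular forms}, Invent. Math. \textbf{109} (1992).

\bibitem[EM22]{EM} E.~Eischen and E.~Mantovan, \emph{Entire theta operators at unramified primes}, Int. Math. Res. Not. (2022).

\bibitem[ERX17]{ERX} M.~Emerton, D.~Reduzzi, and L.~Xiao, \emph{Unramifiedness of Galois representations arising from Hilbert modular surfaces}, Forum Math. Sigma \textbf{5} (2017).

\bibitem[EV92]{EV} H.~Esnault and E.~Viehweg, \emph{Lectures on vanishing theorems}, DMV Seminar \textbf{20}, Birkh\"auser, 1992.

\bibitem[EvdG09]{EvdG} T.~Ekedahl and G.~van der Geer, \emph{Cycle classes of the E-O stratification on the moduli of abelian varieties}, Progr. Math. \textbf{269}, Birkh\"auser, 2009.

\bibitem[FC90]{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[FL82]{FL} J.-M.~Fontaine and G.~Laffaille, \emph{Construction de repr\'esentations $p$-adiques}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{15} (1982).

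\bibitem[GK19]{GK} W.~Goldring and J.-S.~Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. \textbf{217} (2019).

\bibitem[Gro90]{Gross} B.~Gross, \emph{A tameness criterion for Galois representations associated to modular forms (mod $p$)}, Duke Math. J. \textbf{61} (1990).

\bibitem[Kat77]{Katz} N.~Katz, \emph{A result on modular forms in characteristic $p$}, Lecture Notes in Math. \textbf{601}, Springer, 1977.

\bibitem[Lan13]{Lan} K.-W.~Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, Princeton University Press, 2013.

\bibitem[Lang04]{Langer} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004).

\bibitem[LS13]{LS} K.-W.~Lan and J.~Suh, \emph{Vanishing theorems for torsion automorphic sheaves on general PEL-type Shimura varieties}, Adv. Math. \textbf{242} (2013).

\bibitem[MW89]{MW} C.~M\oe glin and J.-L.~Waldspurger, \emph{Le spectre r\'esiduel de $\mathrm{GL}(n)$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{22} (1989).

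\bibitem[Ort26]{Ortiz} M.~Ortiz, \emph{Theta operators on Hodge type Shimura varieties}, arXiv:2601.11260.

\bibitem[Shi14]{Shin} S.~W.~Shin, \emph{On the cohomological base change for unitary similitude groups}, appendix to W.~Goldring, \emph{Galois representations associated to holomorphic limits of discrete series}, Compos. Math. \textbf{150} (2014).

\bibitem[S\"on26]{Sonne} C.~S\"onne, \emph{An exotic congruence for irregular weight Picard modular forms}, arXiv:2610.26807.

\bibitem[Tow26]{PW} \emph{Towards mod $p$ local-global compatibility for partial weight one Hilbert modular forms}, preprint, arXiv:2612.24728.

\bibitem[Wac97]{Wach} N.~Wach, \emph{Repr\'esentations cristallines de torsion}, Compos. Math. \textbf{108} (1997).

\bibitem[Wie14]{Wiese} G.~Wiese, \emph{On Galois representations of weight one}, Doc. Math. \textbf{19} (2014).

\end{thebibliography}

\end{document}
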